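\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{ther}{Theorem}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\def\R{\mathbf{R}}
\def\Z{\mathbf{Z}}
\def\C{\mathbf{C}}
\def\cp{\mathbf{CP}}
\def\rp{\mathbf{RP}}
\def\cpbar{\overline{\mathbf{CP}}{}^{2}}
\def\NN{\mathcal{N}}
\def\RR{\mathcal{R}}
\def\KK{\mathcal{K}}
\def\CC{\mathcal{C}}
\def\ZZ{\mathcal{Z}}
\def\veps{\varepsilon}

\begin{document}

\title[Genus and intersections from Real monopoles]{Genus bounds and geometric intersections from Real non-abelian monopoles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a smooth closed four-manifold with $H_1(X)=0$ and $b_2^+(X)=2$. We show that a surface in $X$ whose self-intersection exceeds a fixed multiple of its genus plus one has a dual class of square zero. We then bound its geometric intersections with other surfaces from below in terms of such classes. The bounds depend only on the intersection form. They determine the growth of the minimal genus on negative classes of $\cp^2\#2\cpbar$. They also answer a question of Strle: in examples where his intersection bound is quadratic in the classes, there is a quartic one. The proof replaces the surface by a closed manifold with an involution, and studies invariant $SU(2)\times U(1)$ monopoles on that manifold.
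\end{abstract}

\maketitle

\section*{Introduction}
Strle \cite{St} extended the Thom conjecture, proved by Kronheimer and Mrowka \cite{KM}, to an adjunction inequality that holds in every smooth four-manifold with $b_1=0$ and $b_2^+=1$. For $b_2^+=n$ his method constrains collections of $n$ disjoint surfaces; see also Konno \cite{Ko}. It says nothing about a single surface once $b_2^+=2$, where the Seiberg-Witten invariants vanish as well. The available bounds then come from branched covers and spin structures \cite{Ro,HS,Br}, and apply to divisible or characteristic classes; see the discussion in \cite{MMRS}.

Any bound for primitive classes must have exceptions, because sections of $S^2$-bundles over $S^2$ are spheres of arbitrarily large self-intersection. Our first result says that, homologically, these are the only ones. All surfaces are closed, connected, oriented and smoothly embedded.

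\begin{ther}\label{A}
For every $b$ there is a constant $C$ with the following property. Let $X$ be a smooth closed connected oriented four-manifold with $H_1(X;\Z)=0$, $b_2^+(X)=2$ and $b_2(X)\le b$. If a surface $\Sigma\subset X$ satisfies
\begin{equation}\label{large}
[\Sigma]^2\ge C\,(g(\Sigma)+1),
\end{equation}
then there is a class $F\in H_2(X;\Z)$ with $F^2=0$ and $F\cdot[\Sigma]=1$.
\end{ther}

We call such an $F$ a {\em fiber class} for $[\Sigma]$. The minimal genus problem is solved in $\cp^2$, $S^2\times S^2$ and $\cp^2\#\cpbar$, and for classes of non-negative square in $\cp^2\#2\cpbar$ \cite{KM,Ru,LL}. Theorem \ref{A} shows that each remaining class $\xi$ of the last manifold is either a section of a ruling, and hence a sphere, or has minimal genus between $|\xi^2|/C-1$ and $3|\xi^2|/2$ (Corollary \ref{neg}).

The second result shows that fiber classes also govern how $\Sigma$ meets other surfaces.

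\begin{ther}\label{B}
The constant in Theorem \ref{A} can be chosen so that the following holds too. Suppose that $\Sigma$ satisfies (\ref{large}). Let $\Sigma'$ be a surface of positive self-intersection which meets $\Sigma$ transversely in $N$ pairs of points of opposite signs. Then some fiber class $F$ for $[\Sigma]$ satisfies
$$[\Sigma]^2\,\big|F\cdot[\Sigma']\big|\le C\Big(g(\Sigma')+N+\sqrt{[\Sigma]^2[\Sigma']^2}\Big).$$
\end{ther}

Consider spheres representing $(p,q,0,0)$ and $(0,0,r,s)$ in $S^2\times S^2\#S^2\times S^2$, with $p,q,r,s\ge2$. Strle proved $N\ge pq+(r-1)(s-1)$, improving on the signature bounds of Gilmer \cite{Gi}, and closed \cite{St} by asking whether such bounds are optimal. They do not even have the right order of growth. For $p=r=2t+1$ and $q=s=2t-1$ his bound is less than $8t^2$, whereas Theorem \ref{B} gives
$$N\ge c\,t^4$$
for some $c>0$ and all large $t$. If the second surface may have any genus, the same bound holds for $g(\Sigma')+N$, and we show that the exponent $4$ is then sharp.

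Part I concerns four-manifolds with an involution whose anti-invariant cohomology has one positive direction. Its main result, Theorem \ref{extremal}, restricts the extremal classes with non-zero Real Seiberg-Witten invariant, in the sense of Tian-Wang \cite{TW}, Nakamura \cite{Na} and Baraglia \cite{Ba}. The use of non-abelian monopoles as a cobordism goes back to Pidstrigach-Tyurin \cite{PT} and Feehan-Leness \cite{FL}. The system with two spinors, the properness of its quadratic term, and the use of bundles of negative second Chern class come from the recent work \cite{ST} on the simple type conjecture. We claim no novelty for the analysis of that system in the absence of an involution, and we prove here what we need of it.

In Part II we join two copies of the complement of $\Sigma$ by a piece built from a hyperelliptic involution. This makes the homology contributed by the handles of $\Sigma$ invariant, so that Part I applies with an error proportional to the genus. A convexity argument then proves Theorems \ref{A} and \ref{B}. The last two sections contain the applications.

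\vskip5mm
\centerline{\large\sc Part I: Real monopole moduli spaces}

\section{The setup}\label{setup}
In Part I, $M$ is a smooth closed connected oriented four-manifold with $H_1(M)=0$, and $\iota$ is an orientation preserving involution whose fixed set is a non-empty, possibly disconnected or non-orientable, two-manifold. Coefficients are integers unless stated otherwise, and we identify $H_2$ with $H^2$. Put
$$\Lambda=\{c\in H^2(M):\iota^*c=-c\},\qquad k=b_2^+(M)-1.$$
We assume that $\Lambda$ has exactly one positive direction. Choose a component of the positive cone of $\Lambda\otimes\R$ and call its elements {\em forward}. For an invariant metric, $\omega$ is the forward self-dual harmonic form of square $1$.

A {\em Real structure} on a hermitian bundle or a $\mathrm{Spin}^c$ structure is a compatible antilinear involution covering $\iota$. All bundles, connections, sections and gauge transformations below are Real. Real line bundles correspond to elements of $\Lambda$, and Real $\mathrm{Spin}^c$ structures to the elements of $\Lambda$ that are characteristic in $H^2(M)$. In Coulomb gauge the abelian gauge group reduces to $\pm1$. See \cite[\S2]{Ba}.

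Let $q(\chi)$ be the trace-free part of $\chi\chi^*$. Normalize Clifford multiplication $\rho$ so that an imaginary one-form $a$ contributes $\rho(d^+a)$ to the Weitzenb\"ock formula. The Real Seiberg-Witten equations are
\begin{equation}\label{sw}
D\chi+\rho(a)\chi=0,\qquad \rho(d^+a)=q(\chi)-\rho(\varpi),\qquad d^*a=0 .
\end{equation}
They force the quadratic form
$$m(\chi)=\frac{i}{2\pi}\int_M\rho^{-1}(q(\chi))\wedge\omega$$
to take the value $\frac i{2\pi}\int\varpi\wedge\omega$. The sign of this number is the {\em chamber}. For a characteristic class $c$ the moduli space has dimension
$$d(c)=\frac{c^2-\sigma(M)}8-1,$$
and its class in $H_{d(c)}(\rp^\infty;\Z/2)$ is the invariant. Let $S\subset\Lambda$ be the set of classes with non-zero invariant in the positive chamber. We use the following facts; the formulas quoted are in \cite[\S1.2]{Ba}.

\begin{itemize}
\item[(S1)] By conjugation, the invariant of $c$ in the negative chamber is that of $-c$ in the positive one. By the wall-crossing formula, if $d(c)\ge0$, then exactly one of $\pm c$ lies in $S$.
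\item[(S2)] Let $M'$ be the equivariant connected sum of $M$ with $(\cpbar,\mathrm{conj})$, or with two copies of $\cpbar$ exchanged by the involution. By the connected sum formula, an anti-invariant characteristic class of $M'$ with $d\ge0$ lies in $S(M')$ if and only if its restriction lies in $S$.
\end{itemize}

If $c\cdot\omega>0$, the unperturbed equations belong to the positive chamber. The usual curvature estimate therefore bounds $c\cdot\omega$ from above on $S$, while $c^2$ is bounded from below. So for a forward $h$, only finitely many $c\in S$ have $c\cdot h$ above a given value, locally uniformly in $h$. We write $S_h$ for the finite set on which $c\cdot h$ is maximal.

\begin{lemma}\label{adj}
Let $\Sigma'\subset M$ be a surface disjoint from $\iota\Sigma'$, with $[\Sigma']-\iota_*[\Sigma']$ forward. Then $c\cdot[\Sigma']\le2g(\Sigma')$ for all $c\in S$.
\end{lemma}
\begin{proof}
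This is the argument of \cite{KM}. Suppose $c\cdot[\Sigma']>0$, and add a handle if $\Sigma'$ is a sphere. Blow up $[\Sigma']^2$ points of $\Sigma'$ and their images. We get a surface $\Sigma''$ of square zero and, by (S2), a class $c''\in S$ with $c''\cdot[\Sigma'']=c\cdot[\Sigma']+[\Sigma']^2$. Stretch the necks around $\Sigma''$ and $\iota\Sigma''$. The ray of $\omega$ converges to that of $[\Sigma'']-\iota_*[\Sigma'']$, so eventually $c''\cdot\omega>0$. The unperturbed equations thus have solutions for all long necks, which gives $c''\cdot[\Sigma'']\le2g(\Sigma'')-2$ by \cite{KM}.
\end{proof}

The next lemma is the Real form of a relation of Fintushel and Stern \cite{FS}. The proof uses the excision device of Bauer \cite{Bau}.

\begin{lemma}\label{sphere}
Let $B\subset M$ be an invariant sphere of negative square on which $\iota$ acts as a reflection. If $c$ and $c'=c\pm2[B]$ both have $d\ge0$, then $c\in S$ if and only if $c'\in S$.
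\end{lemma}
\begin{proof}
Let $V$ be an invariant tubular neighborhood of $B$, with an invariant metric of positive scalar curvature that is cylindrical near the lens space $\partial V$. Write $M=M_0\cup([0,3T]\times\partial V)\cup V$, and let $\hat V$ be $V$ with an infinite cylinder attached. Constants in this proof are independent of $T$.

The two Real $\mathrm{Spin}^c$ structures agree off $B$. On $\hat V$ give them connections with $L^2$ harmonic determinant curvature. This curvature is anti-self-dual and decays exponentially \cite{APS}. The Dirac operators $\hat D,\hat D'$ are then injective, with cokernels of dimensions $j,j'$, and $d(c)+j=d(c')+j'$. Cutting off the curvature near $2T$ gives background connections on $M$. We take them equal on $M_0\cup([0,2T]\times\partial V)$, and independent of $T$ on $M_0$. For $\varpi$ take $-2\pi i$ times the self-dual part of a fixed closed form in a forward class, supported in $M_0$.

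Coclosed one-forms satisfy $\|a\|_2\le K\|d^+a\|_2$. Indeed, $M$ is covered by a chain of pieces of finitely many shapes, with $b_1=0$ and connected overlaps. On each piece $a$ is exact up to an error bounded by $da$. The primitives can be patched, and a coclosed form minimizes the norm modulo exact forms.

In (\ref{sw}), multiply $\rho(a)\chi$ and $q(\chi)$ by an invariant function $\beta$. Deform $\beta$ linearly from $1$ to a cut-off that equals $1$ on $M_0$, vanishes beyond $T$, and has $|d\beta|\le2/T$. In the Weitzenb\"ock formula the quartic term controls $\chi$ on $M_0$, and the scalar curvature controls it elsewhere. The only new term contains $d\beta\wedge a$. Thus $y=\|\chi\|_{4}^2$ satisfies
\begin{equation}\label{gap}
y\le K+\frac KT\,y(1+y).
\end{equation}
For $T$ large no solution has $y=2K$, and at the start all solutions have $y<2K$. The solutions with $y<2K$ form a compact family by the usual bootstrapping, since $d\beta\wedge a$ is bounded in $L^4$. So they compute the invariant throughout.

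Next add a term $Jw$ to the Dirac equation. Here $w\in\R^j$ is a new unknown, odd under $\pm1$, and $J$ is an isometry onto the cokernel of $\hat D$, cut off near $2T$. Since $D^*J\to0$ and $\beta=0$ on the support of $J$, the estimate (\ref{gap}) persists with $|w|^2$ added to $y$. The old moduli space is the zero set of $w$, so the new one, of dimension $d(c)+j$, defines the same element of $\Z/2$. Adjoin also the linear equation $\hat D'\chi'+J'w'=0$ on $\hat V$, whose operator is invertible.

Finally, rotate the pair $(\chi,\chi')$ through an angle going from $0$ to $\pi/2$ over $[T,2T]$. This exchanges the two copies of $V$. It carries our system to the corresponding system for $c'$, up to a linear term of order zero and size $O(1/T)$. Such a term can be deformed to zero without losing (\ref{gap}).
\end{proof}

\section{Monopoles with two spinors}
Fix characteristic classes $c_1,c_2\in\Lambda$, and $\delta\in\Lambda$ with $\delta^2>1$. Let $W_1,W_2$ be the spinor bundles of $c_1$ and $-c_2$, and $L_\delta$ the line bundle of $\delta$, all with fixed connections. A {\em configuration} consists of
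\begin{itemize}
\item a hermitian bundle $E$ of rank two, whose {\em level} $\ell=-c_2(E)$ is non-negative, and a unitary isomorphism $\theta\colon\det E\to L_\delta$;
\item a connection $A$ on $E$ making $\theta$ parallel, and a coclosed imaginary one-form $a$;
\item spinors $\phi\in\Gamma(W_1^+\otimes E)$ and $\psi\in\Gamma(W_2^+\otimes E)$.
\end{itemize}
All fields are of class $L^8_1$, and we write $\Psi=(\phi,\psi)$. The group $\Gamma=(\Z/2)^2$ acts by changing the signs of $\theta$ and $\phi$.

Let $\mu(\phi)$ be the component of $\phi\phi^*$ in $i\mathfrak{su}(W^+)\otimes i\mathfrak{su}(E)$, and $q(\phi)$ the trace-free part of $\operatorname{tr}_E\phi\phi^*$. With $F_{A,0}$ the trace-free curvature and $\varpi=-2\pi i\omega$, the equations are
\begin{equation}\label{eq}
\begin{aligned}
D_A\phi+\rho(a)\phi&=P_1,&\qquad \rho(F_{A,0}^+)&=\mu(\phi)+\mu(\psi)+P_3,\\
D_A\psi&=P_2,& \rho(d^+a)&=q(\phi)-\rho(\varpi).
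\end{aligned}
\end{equation}
The perturbations $P_i$ are described below. The last equation gives $m(\phi)=1$, so $\phi\ne0$. Hence a solution has no non-trivial automorphisms.

\begin{lemma}[cf.\ \cite{ST}]\label{proper}
Pointwise, $|\Psi|^4\le K\big(|\mu(\phi)+\mu(\psi)|^2+|q(\phi)|^2\big)$.
\end{lemma}
\begin{proof}
If an element of $\C^2\otimes\C^2$ has singular values $\alpha,\beta$, its image under $\mu$ has the eigenvalues $(\alpha^2+\beta^2)/4\pm\alpha\beta$ and, twice, $-(\alpha^2+\beta^2)/4$. So $\mu(\psi)$ is zero or has at least two negative eigenvalues. If $q(\phi)=0$ and $\phi\ne0$, then $\alpha=\beta$ and $-\mu(\phi)$ has exactly one. The right-hand side therefore vanishes only at $\Psi=0$.
\end{proof}

We need perturbations that are insensitive to bubbling. Let $G=(1+\nabla_A^*\nabla_A)^{-1}$ act on sections of $E$. By Kato's inequality it is bounded from $L^4$ to $L^\infty$, independently of $A$. A {\em word} in $\phi$ is a section
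$$v=Gf_jGf_{j-1}\cdots G(f_1\phi)$$
of $E$. Here $f_1$ is a section of $(W_1^+)^*$ and the other $f_i$ are functions, taken from fixed countable dense sets of smooth Real sections; the set of functions contains $1$. Words in $\psi$ are defined in the same way.

\begin{lemma}\label{words}
A bounded measurable bundle map intertwining the operators $G$ is parallel. The closure in $L^2$ of the $C^\infty(M)$-span of the words in $\phi$ is $L^2(E_\phi)$, where $E_\phi$ is the smallest parallel subbundle with $\phi\in W_1^+\otimes E_\phi$. The same holds for $\psi$.
\end{lemma}
\begin{proof}
Such a map preserves $L^2_2$, and commutes with $\nabla^*\nabla$ and with every function $f$. It then commutes with $[\nabla^*\nabla,f]=d^*df-2\nabla_{\operatorname{grad}f}$, so it is parallel. The closed span of the words is invariant under $G$ and under multiplication by functions, so the orthogonal projection onto it is such a map. Its image contains every $f_1\phi$, because $G$ is injective.
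\end{proof}

A configuration is {\em split} if $E_\phi$ and $E_\psi$ both have rank at most one. Our perturbations are sums of two parts, both $\Gamma$-equivariant.

A {\em linear perturbation} has $P_3=0$, $P_1=\sum b_j\otimes v_j$ and $P_2=\sum b'_j\otimes v'_j$. The sums are finite, the $v_j$ are words in $\phi$, the $v_j'$ are words in $\psi$, and the coefficients are smooth negative spinors.

A {\em bounded perturbation} is a series of terms
$$(1+\|\Psi\|_4^4)^{-2}\Big(\int_M|w\wedge w'|^2\Big)\,Y .$$
Here $v,v',w,w'$ are words in one and the same spinor, and $Y$ contributes to one of the $P_i$. For $P_1$ and $P_2$ it is $b\otimes(vv'^*)z$, where $z$ is a word in $\phi$ and $\psi$ respectively. For $P_3$ it is the component of $b\otimes vv'^*$ in $i\mathfrak{su}(W^+)\otimes i\mathfrak{su}(E)$. The coefficient $b$ runs through a countable dense set. Each term is uniformly bounded in $L^\infty$, is smooth with compact derivative, and vanishes to second order at split configurations. We take the coefficients of the series in a weighted $\ell^1$ space. The weights are chosen so that the series converges uniformly, and with all derivatives on bounded sets.

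\section{Compactness and regularity}
Fix a bounded perturbation, and let the linear perturbation $p$ vary in an open subset $Q$ of a finite dimensional space. Let $\widetilde\NN$ be the set of isomorphism classes of pairs consisting of $p$ and a solution of (\ref{eq}) of any level. Give it the weakest topology in which $p$, $a$, and all $\langle v,v'\rangle$ and $\theta(v\wedge v')$, for words $v,v'$, are continuous, using the $L^2$ norm on sections. Put $\NN=\widetilde\NN/\Gamma$. This space does not record the positions of bubbles.

\begin{proposition}\label{compact}
The space $\NN$ is metrizable and $\NN\to Q$ is proper. The level is upper semicontinuous and is bounded over compact sets. On each level the topology is the usual one.
\end{proposition}
\begin{proof}
Suppose the listed data agree for two solutions. Matching their words defines an isometry between the bundles $E_\phi+E_\psi$. It is parallel by Lemma \ref{words}, and it matches the spinors and the Real structures. In rank two it preserves $\theta$, and in rank one it has a unique extension that does. So the data separate points, which gives metrizability.

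For $p$ in a compact set we have $|P_3|\le K$ and $|P_1|+|P_2|\le K(1+\|\Psi\|_4)$. Pair the Weitzenb\"ock formula with $|\Psi|^{2j}\Psi$ and use Lemma \ref{proper}:
$$\int|\Psi|^{2j+4}\le K_j\int\Big(|\Psi|^{2j+2}+(|P_1|^2+|P_2|^2)|\Psi|^{2j}\Big).$$
The case $j=0$ bounds $\|\Psi\|_4$. The other cases then bound $\Psi$ and $F_A^+$ in every $L^r$ with $r<\infty$. By the Chern-Weil formula, $\|F_{A,0}^+\|^2-\|F_{A,0}^-\|^2$ is a positive multiple of $\delta^2+4\ell$. This bounds $\ell$ and $\|F_A\|_2$.

Uhlenbeck's theorems \cite{U1,U2} now apply, as in \cite[\S3]{Kr}. A sequence of solutions has a subsequence converging, after changes of gauge, weakly in $L^8_{1,loc}$ off a finite set. The limit extends to an $L^8_1$ configuration on some bundle over $M$. The Real structures and the maps $\theta$ converge and extend, since they are parallel.

The words converge boundedly almost everywhere. Indeed, suppose inductively that $\sigma_i\to\sigma$ in $L^4$. The sections $G_{A_i}\sigma_i$ are uniformly bounded and have bounded energy. Any limit $v$ solves $(1+\nabla_A^*\nabla_A)v=\sigma$ off the finite set. As points have zero capacity, $v=G_A\sigma$.

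It follows that the perturbations converge, that the limit solves (\ref{eq}), and that the sequence converges in $\NN$. By the equations $F^+$ converges strongly in $L^2$, so only anti-self-dual curvature can be lost, and a loss raises the level. If the level is unchanged, there is no concentration, and ellipticity gives convergence in $L^8_1$ on $M$.
\end{proof}

By the {\em strata} of $\NN$ we mean the sets of non-split solutions of a given level with $\psi\ne0$, and those with $\psi=0$. On the former $\Gamma$ acts freely, since a stabilizer would give a parallel automorphism other than $\pm1$ having both spinors as eigenvectors. Put $u=(c_1-c_2)/2$ and
\begin{equation}\label{dim}
r=2d(c_1)+2d(c_2)+u\cdot\delta-k,\qquad r_\psi=2d(c_2)+2+\tfrac12(\delta^2-c_2\cdot\delta).
\end{equation}

\begin{proposition}\label{regular}
For a generic bounded perturbation all strata are cut out transversely. At level $\ell$ their dimension is $\dim Q+r-2\ell$ if $\psi\ne0$, and $\dim Q+r-r_\psi-3\ell$ if $\psi=0$, where in the latter case the equation for $\psi$ is omitted.
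\end{proposition}
\begin{proof}
At a non-split solution the words in one of the spinors span $E$ almost everywhere. So some $w\wedge w'$ is non-zero, and the $vv'^*$ span $\operatorname{End}E$ almost everywhere. The bounded perturbations therefore span a dense subspace in the targets of the first three equations. Restricting to Real coefficients loses nothing, since the hermitian $L^2$ product of Real sections is real. In the last equation $d^+a$ fills the complement of $\omega$, and scaling $\phi$ changes $m(\phi)$. The Sard-Smale theorem gives transversality.

The Real part of a complex operator has real index equal to the complex index. So the Dirac operators contribute
$$2d(c_1)+2+\tfrac12(\delta^2+c_1\cdot\delta)+\ell\quad\hbox{and}\quad r_\psi+\ell,$$
and the equation for $a$ contributes $-1$.

The invariant part of the anti-self-duality complex of $\mathfrak{su}(E)$ has index equal to half the sum of the ordinary index and the Lefschetz number. Over each fixed point the involution has trace $-1$ on $\mathfrak{su}(E)$, and its eigenbundles are real. By the equivariant index theorem the Lefschetz number is thus independent of $E$. For $E=\C\oplus L_\delta$ the diagonal part contributes $-1$, and the off-diagonal part contributes $-\delta^2-1-b_2^+(M)$. In general we therefore get $-\delta^2-4\ell-k-3$. Adding the contributions gives the stated dimensions.
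\end{proof}

\section{Extremal classes}
We first describe the split solutions. For such a solution, let $l$ be the class of $L=E_\phi$, and put $e=2l-\delta$. Then
$$\ell=l^2-l\cdot\delta\ge0,\qquad e^2=\delta^2+4\ell>1.$$
In particular $L\not\cong L^\perp$, so $\psi$ lies in $L$ or in $L^\perp$. We record this by a sign $+$ or $-$, and call $\tau=(l,\pm)$ the {\em type}. The curvature equations give
$$m(\phi)=1,\qquad m(\psi)=\pm(e\cdot\omega-1).$$
Since $|e\cdot\omega|>1$, we have $\psi\ne0$. The solutions of type $\tau$ are smooth and form a closed subset $\RR_\tau\subset\NN$, unaffected by the bounded perturbation. Over a compact set of parameters only finitely many types occur.

Let $\CC_\tau$ be the space of smooth configurations of type $\tau$ that satisfy the two curvature equations, modulo isomorphism and $\Gamma$. These equations determine the connections from the spinors. So $\CC_\tau$ is a product of two non-zero level sets of $m$, each divided by $\pm1$. As $m$ has infinite positive and negative index, the level sets are weakly contractible. Hence $\CC_\tau$ has the homology of $\rp^\infty\times\rp^\infty$.

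In the equations for the two abelian connections coupled to $\phi$ and $\psi$, the terms $q(\phi),q(\psi)$ occur with the positive definite matrix $\frac12\left(\begin{smallmatrix}3&\pm1\\ \pm1&1\end{smallmatrix}\right)$. Deform it linearly to the identity and deform $p$ to zero, keeping $m(\phi)$ and $m(\psi)$ fixed. The a priori bounds persist, and we arrive at two copies of (\ref{sw}). Thus the mod $2$ class in $\CC_\tau$ of a regular fiber $\RR_{\tau,p}$ is the product of two Real Seiberg-Witten invariants, in the chambers given by $m(\phi)$ and $m(\psi)$.

\begin{lemma}\label{bound}
Let all fibers $\RR_{\tau,p_0}$ be regular. There is a finite dimensional parameter set $Q\ni p_0$ such that, for each type occurring at $p_0$, the space $\RR_\tau$ is cut out transversely, and $\RR_{\tau,p_0}$ bounds mod $2$ in $\RR_\tau$ if it bounds in $\CC_\tau$.
\end{lemma}
\begin{proof}
By Lemma \ref{words}, linear perturbations span a dense subspace in the targets of the abelian Dirac equations. The constraints on $m$ are regular, by scaling. So over a compact set of parameters, finitely many further parameters give transversality.

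Let $K\to\CC_\tau$ be a finite chain bounded by $\RR_{\tau,p_0}$. Since $G^2$ maps $L^2$ onto $L^2_4$, the words in $\phi$ have no common zero. By compactness, finitely many of them, $v_j$, have no common zero at any configuration of $K$. Let $\sigma$ be the error in the Dirac equation for $\phi$ at the parameter $p_0$. The coefficients $b_j=\langle\sigma,v_j\rangle/\sum|v_i|^2$ satisfy $\sum b_j\otimes v_j=\sigma$, and do not depend on the representative of the configuration. Do the same for $\psi$. This lifts $K$ to the space of split solutions parametrized by the Banach space $\mathcal B$ of continuous coefficients, with $b_j=0$ on $\partial K$.

Choose a finite dimensional space $Q_0\subset\mathcal B$ of smooth coefficients that gives transversality along $K$. The projection of the solution space to $\mathcal B/Q_0$ is a submersion near $K$. So a close approximation of $K\to\mathcal B/Q_0$, fixed on $\partial K$, lifts to the solution space. Choose it with values in a finite dimensional space of smooth coefficients. Doing this for each type, and then adding parameters for transversality, gives $Q$.
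\end{proof}

Let $h\in\Lambda$ be forward and $c_1,c_2\in S_h$. A {\em competitor} for the triple $(c_1,c_2,\delta)$ is a non-zero $l\in\Lambda$ with
$$c_1+2l\in S_h,\qquad c_2-2l\in S_h,\qquad l^2\ge l\cdot\delta .$$

\begin{proposition}\label{relation}
If $\delta\in\Lambda$ and $(c_1,c_2,\delta)$ has no competitor, then
$$\max\{d(c_1),d(c_2)\}+u\cdot\delta\le k.$$
\end{proposition}
\begin{proof}
Exchanging $c_1,c_2$ and changing the sign of $\delta$ preserves the hypothesis. So it suffices to rule out $d+u\cdot\delta>k$, where $d=d(c_1)$. Add $d(c_2)$ copies of $(\cpbar,\mathrm{conj})$, and extend $c_1,c_2,\delta$ by $1,3,0$ times each generator. By (S2) this creates no competitor, so we may assume $d(c_2)=0$. Adding a multiple of $h$ to $\delta$ changes neither hypothesis nor conclusion. We may thus assume that $\delta$ is forward, $\delta^2>1$, $\delta\cdot h\ge2c_1\cdot h$ and $r_\psi>r$. By (\ref{dim}) we have $r>d$.

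{\em Only one type has a non-zero class.}
If $e$ is forward, the class $c_1+\delta+e$ of $\phi$ pairs with $h$ above the maximum, so it is not in $S$. If $-e$ is forward and the sign is $-$, then $m(\psi)>0$, and the same applies to the class $-c_2+\delta-e$ of $\psi$. If $-e$ is forward and the sign is $+$, then $m(\psi)<0$. By (S1) the product of the invariants is then non-zero only if $c_1+2l$ and $c_2-2l$ lie in $S$. Both must lie in $S_h$, so $l=0$. For the remaining type $\tau_0=(0,+)$ the class is $[\rp^d\times\mathrm{pt}]$.

{\em Cutting down.}
Choose $p_0$ and $Q$ as in Lemma \ref{bound}, and then a bounded perturbation as in Proposition \ref{regular}. The closed set $\{\psi=0\}$ is disjoint from the split solutions and misses the generic fiber of $\NN\to Q$. We discard it, together with the $\RR_\tau$ that do not meet the fiber over $p_0$.

On the rest choose continuous functions $\zeta$ to $\R^d$ and $\upsilon$ to $\R^{r-d-1}$, defined on $\widetilde\NN$. We require $\zeta$ to be odd in $\phi$ and even in $\theta$, and $\upsilon$ to be even in $\phi$ and odd in $\theta$. We can make $\zeta$ smooth and transverse to zero on $\RR_{\tau_0}$, and $(\zeta,\upsilon)$ smooth and transverse on each stratum. To do so, go through the strata by decreasing level, approximate with an error tending to zero at the frontier, and extend by Tietze's theorem. The same procedure makes any continuous function smooth on strata.

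Let $\ZZ$ be the zero set of $(\zeta,\upsilon)$ in the strata. Its level zero part is a manifold of dimension $\dim Q+1$, and its other strata have codimension at least two.

Choose functions $f_\tau\ge0$, smooth on strata, that vanish exactly on $\RR_\tau$. We work over a relatively compact open subset of $Q$ containing $p_0$ and the projections of the chains of Lemma \ref{bound}. For small generic $\veps$ put $\ZZ_\tau=\ZZ\cap\{f_\tau=\veps\}$. For generic $p$ near $p_0$, the part of the fiber $\ZZ_p$ where all $f_\tau\ge\veps$ is a compact one-manifold. So if $n_\tau$ is the number of points of $\ZZ_\tau$ over $p$, then $\sum n_\tau$ is even.

{\em If $\tau\ne\tau_0$, then $n_\tau$ is even.}
Embed the manifold $\RR_\tau$ in a Euclidean space, extend the embedding to $\NN$, smooth it on strata and compose with a tubular retraction. For small $\veps$ this gives a map $\pi\colon\ZZ_\tau\to\RR_\tau$ that commutes with the projections to $Q$ up to an arbitrarily small error. The strata of $\ZZ_\tau$ of positive level have dimension at most $\dim Q-2$. Hence they miss a generic $p$ during the linear homotopy between the two maps to $Q$, and $n_\tau$ is congruent to the number of points of $\pi^{-1}(\RR_{\tau,p})$.

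The cycle $\RR_{\tau,p}$ bounds a chain of codimension $\dim Q-1$ in $\RR_\tau$. In general position this chain misses the images of the strata of positive level. Its preimage under $\pi$ is a compact mod $2$ one-chain with boundary $\pi^{-1}(\RR_{\tau,p})$.

{\em The number $n_{\tau_0}$ is odd.}
By semicontinuity, a neighborhood of $\RR_{\tau_0}$ lies in level zero. On $\RR_{\tau_0,p}$ each component of $\zeta$ is a section of the tensor product of the two tautological line bundles. The class of $\RR_{\tau_0,p}$ is $[\rp^d\times\mathrm{pt}]$, so $\zeta$ has an odd number of zeros there.

At such a zero the stabilizer in $\Gamma$ changes the sign of $\theta$, and is realized by $\operatorname{diag}(1,-1)$. It acts trivially on the diagonal part of the deformation complex, which is regular of index $d$. It acts by $-1$ on the rest, which has index $r-d$. A Kuranishi model is therefore an odd map $\kappa(t,\cdot)\colon\R^{j+r-d}\to\R^j$, depending on $t$ in a ball $B^d$.

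The parity of the number of ends of $\ZZ_p$ at this point is the relative Euler number of $(\zeta,\kappa,\upsilon)$ on $B^d\times\rp^{j+r-d-1}$. The function $\zeta$ has degree $\pm1$ on $B^d$. The pair $(\kappa,\upsilon)$ is a section of $j+r-d-1$ copies of the tautological bundle. So the Euler number is $1$, and $\sum n_\tau$ is odd, a contradiction.
\end{proof}

We now remove the hypothesis on competitors. Let $\delta^\perp$ be the projection of $\delta$ to the negative definite space $h^\perp$.

\begin{theorem}\label{extremal}
For all forward $h\in\Lambda$, all $c_1,c_2\in S_h$ and all $\delta\in\Lambda$,
$$2d(c_1)+2d(c_2)+\tfrac12(c_1-c_2)\cdot\delta+(\delta^\perp)^2\le4k.$$
\end{theorem}
\begin{proof}
Call the left-hand side $\Phi(c_1,c_2,\delta)$. It has a maximum, since $S_h$ is finite and $\delta^\perp$ ranges over a lattice. Among the maximizing triples take one with $\delta^\perp$ shortest. Suppose $l$ is a competitor. Then $l\cdot h=0$, and expanding the squares gives
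$$\Phi(c_1,c_2,\delta-l)+\Phi(c_1+2l,c_2-2l,\delta-l)=2\Phi(c_1,c_2,\delta)+2(l^2-l\cdot\delta).$$
So both new triples are maximizing. But $(\delta^\perp-l)^2\ge(\delta^\perp)^2-l^2>(\delta^\perp)^2$, contrary to our choice. Hence Proposition \ref{relation} applies. Comparison with $\delta=0$ shows that $u\cdot\delta\ge0$, and so $\Phi\le4(k-u\cdot\delta)+u\cdot\delta\le4k$.
\end{proof}

\vskip1cm
\centerline{\large\sc Part II: Genus and intersection bounds}

\section{A closed manifold associated to a surface}
Let $X$ be as in Theorem \ref{A} and let $\Sigma\subset X$ have genus $g$ and class $\xi$. Put
$$n=\xi^2,\qquad k=2g+2,\qquad s=n-2k,$$
and assume $s\ge2$. Give $H_2(X)\oplus\Z^s\oplus\Z^k$ the form
$$(x;\veps;\eta)^2=2x^2-2\sum\veps_i^2-\sum\eta_j^2 .$$
The vector $\nu=(\xi;1,\ldots,1;2,\ldots,2)$ is primitive and has square zero. Its orthogonal complement is defined by $x\cdot\xi=\sum\veps_i+\sum\eta_j$.

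\begin{proposition}\label{model}
There is a pair $(M,\iota)$ as in Section \ref{setup} with the following properties.
\begin{itemize}
\item[(a)] $b_2^+(M)=k+1$ and $\sigma(M)=2\sigma(X)-2s-k$.
\item[(b)] $\Lambda=\nu^\perp/\Z\nu$. The complement of a neighborhood of $\Sigma$ embeds in $M$, disjointly from its image under $\iota$. A surface $\Sigma'$ in it has $[\Sigma']-\iota_*[\Sigma']=([\Sigma'];0;0)$.
\item[(c)] For standard basis vectors $e_i,e_j$, the class $B_{ij}=(0;-e_i;e_j)$ is represented by an invariant sphere on which $\iota$ is a reflection.
\item[(d)] The characteristic classes in $\Lambda$ are those represented with $x$ characteristic and all $\veps_i,\eta_j$ odd. For these,
\begin{equation}\label{dc}
d(c)+1=\frac{x^2-\sigma(X)}4-\sum\frac{\veps_i^2-1}4-\sum\frac{\eta_j^2-1}8 .
\end{equation}
\end{itemize}
\end{proposition}
\begin{proof}
Present $\Sigma$ as a double cover of $\cp^1$ with $k$ branch points. Let $P_0$ be the pull-back to $\Sigma$ of the ruled surface $\mathbf P(\mathcal O(g+1)\oplus\mathcal O)$, with the orientation opposite to the complex one. Let $\iota$ be the deck transformation. The tautological section of the double cover and its image under $\iota$ are sections of square $-k$. We orient them by projection to $\Sigma$. They meet negatively in $k$ fixed points.

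Near such a point $\iota(t,w)=(-t,w)$, and the sections are $w=\pm t$. In the oriented coordinates $z_1=\operatorname{Re}w+i\operatorname{Im}t$ and $z_2=\operatorname{Im}w-i\operatorname{Re}t$, the involution is complex conjugation and the sections are the lines $z_2=\mp iz_1$. Blow up each of the $k$ points in these coordinates. We obtain $P=P_0\#k\cpbar$, with an involution that exchanges two disjoint surfaces $\Sigma_\pm$ of square $-2k$. It reflects the exceptional spheres $R_j$, and $R_j\cdot\Sigma_\pm=\pm1$. The $R_j$ are a basis of the anti-invariant part of $H_2(P)$.

Blow up $X$ at $s$ points of $\Sigma$, with exceptional spheres $E_i$. This gives $X_1$ and a surface $\Sigma_1$ of square $2k$. Let $Z$ be its exterior; then $H_1(Z)=0$. Let $P^\circ$ be the exterior of $\Sigma_+\cup\Sigma_-$, and form the equivariant fiber sum
$$M=Z\cup P^\circ\cup\iota Z .$$
Since $H_1(P^\circ)$ is carried by the boundary, $H_1(M)=0$. Additivity of the signature and of the Euler characteristic gives (a).

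The {\em rim tori}, that is, the preimages in $\partial Z$ of curves in $\Sigma$, have invariant classes in $M$. Indeed, $\iota$ acts by $-1$ on $H_1(\Sigma)$, and the meridians of $\Sigma_+$ and $\Sigma_-$ are opposite ends of an annulus in the fiber. This is the reason for using a hyperelliptic involution.

For $(x;\veps;\eta)\in\nu^\perp$, the classes $x_1=x-\sum\veps_iE_i$ and $\sum\eta_jR_j$ meet $\Sigma_1$ and $\Sigma_+$ equally often. So $x_1$, $\sum\eta_jR_j$ and $-\iota_*x_1$ glue to an anti-invariant class. The ambiguity in this equivariant gluing is $T-\iota_*T=0$, with $T$ a sum of rim tori. We get a map $\nu^\perp\to\Lambda$ preserving the forms.

This map is onto. A class $l\in\Lambda$ vanishes on rim tori, so its restriction to $Z$ extends over $X_1$. After subtracting an element of the image, $l$ vanishes on $Z$ and $\iota Z$. It then comes from a class in $H_2(P^\circ)$, which is unique, and hence anti-invariant, because $H^1(Z)=0$. Its image in $H_2(P)$ is $\sum\eta_jR_j$ with $\sum\eta_j=0$. Subtracting $(0;0;\eta)$ leaves a sum of rim tori, which is both invariant and anti-invariant, and so is zero. Since $\Lambda$ is non-degenerate, the kernel is $\Z\nu$. This proves (b), and shows that $\Lambda$ has one positive direction.

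For (c), join the punctured spheres $E_i$ and $\iota E_i$ to the twice punctured sphere $R_j$ by a tube and its image.

For (d), note that the canonical class of the Hirzebruch surface, plus $g+1$ fibers, is even. So the canonical bundle of the complex surface underlying $P_0$ has a square root pulled back from the quotient. This is an invariant spin structure. As the fixed set has codimension two, it gives a Real $\mathrm{Spin}^c$ structure \cite{Ba}, and by connected sum we get one on $P$. Its restriction to $P^\circ$ extends over $Z$, because $H^3(Z,\partial Z)=0$, and then over $\iota Z$ by symmetry.

Thus $\Lambda$ contains a characteristic class $c$. Its restriction to $Z$ is characteristic, so after adding $\nu$ if necessary, $x$ is characteristic and the $\veps_i$ are odd. The $\eta_j$ are odd, since $c\cdot B_{ij}=2\veps_i-\eta_j$ and $B_{ij}^2=-3$. The characteristic classes in $\Lambda$ form the coset $c+2\Lambda$, and (\ref{dc}) follows from (a).
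\end{proof}

\section{Proof of the main theorems}
Assume (\ref{large}). Constants implied by $O(\cdot)$ depend only on $b$. We take $C$ so large that each term $O(k+\sqrt n)$ below is a negligible fraction of $n$.

If $\xi$ were divisible by a prime, the inequality of Rokhlin and Hsiang-Szczarba \cite{Ro,HS} would give $2g+b_2(X)\ge\frac49n-|\sigma(X)|$. So $\xi$ is primitive.

Form $M$ as in Proposition \ref{model}. There is an orthogonal splitting
$$\Lambda\otimes\R=\{(\kappa;0;0):\kappa\in\xi^\perp\otimes\R\}\oplus V,$$
where $V$ is the negative definite space of vectors $(0;\veps;\eta)$. We write $\kappa(c)$ and $c^V$ for the components of $c$, and $|\cdot|$ for the norm on any negative definite space. Products of the $\kappa$'s are taken in $X$.

Let $\mathbf H$ be the hyperbolic space of forward vectors of square $1$ in $\xi^\perp\otimes\R$. Put $\KK=\kappa(S)$, and for $h\in\mathbf H$ let
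$$t(h)=\max_{\kappa\in\KK}\kappa\cdot h .$$
Let $\KK_h$ be the convex hull of the finitely many $\kappa$ attaining the maximum. We call the extreme points of the polytopes $\KK_h$ {\em vertices}.

\begin{lemma}\label{vertex}
Each vertex $\kappa$ satisfies $\kappa^2=-n+O(k)$, and equals $\kappa(c)$ for some $c\in S$ with $|c^V|^2\le13k$.
\end{lemma}
\begin{proof}
There is a rational direction $h$ with $\KK_h=\{\kappa\}$. Take $c=(x;\veps;\eta)\in S_h$ with $d(c)$ maximal. By Lemma \ref{sphere}, $|2\veps_i-\eta_j|\le3$ for all $i,j$, since otherwise one of $c\pm2B_{ij}$ would be in $S_h$ and have larger $d$. So the $\veps_i$ take at most two values, which differ by $2$. Adding a multiple of $2\nu$, assume these are among $\pm1$.

Let $a$ be the number of entries with the less frequent value. If $a>0$, all $\eta_j$ are $\pm1$. The moves $c\mapsto c\pm2B_{ij}$ that exchange an $\veps_i$ with an $\eta_j$ of opposite sign then preserve $d$. So any permutation of the $\veps_i$ keeps us in $S_h$.

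Let $c'\in S_h$ be obtained by exchanging the $a$ entries with $a$ of the others; if $a=0$, let $c'=c$. Let $J$ be the set of $i$ for which $\veps_i$ has decreased, and $1_J$ its indicator. Since $\xi$ is primitive, there is a class $\delta=(y;-1_J;0)\in\Lambda$, and $\frac12(c-c')\cdot\delta=2a$.

A competitor $l$ for $(c,c',\delta)$ has $\kappa(l)=0$. So $l=(0;\alpha;\beta)$ with integer entries of sum zero, and
$$0\le l^2-l\cdot\delta=-2\sum_{i\in J}\alpha_i(\alpha_i+1)-2\sum_{i\notin J}\alpha_i^2-\sum\beta_j^2 .$$
All entries are then $0$ or $-1$, so $l=0$, which is excluded. Proposition \ref{relation} gives $d(c)+2a\le k$.

Now renormalize so that the more frequent value is $1$. In $c-\nu$ at most $k/2$ of the $\veps$-entries are non-zero, and these are $\pm2$. The $\eta$-entries have absolute value at most $3$. The component of $x-\xi$ along $\xi$ has non-negative square, so $|c^V|^2\le4k+9k$. Finally,
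$$2\kappa^2-|c^V|^2=c^2=\sigma(M)+8(d(c)+1)=-2n+O(k).\qedhere$$
\end{proof}

For $h\in\mathbf H$ and $x\in H_2(X;\R)$, let $x^\perp$ be the component orthogonal to $\xi$ and $h$. Define a Euclidean norm by
$$\|x\|_h^2=\frac{(x\cdot\xi)^2}n+(x\cdot h)^2+|x^\perp|^2 .$$
The intersection form identifies this normed space isometrically with its dual. In particular, the integral classes of norm less than $1$ span a totally isotropic sublattice.

We use Khinchin's transference theorem in the following form (see \cite{Ha}). If a lattice has rank at most $b$, and a functional $z$ takes integer values on all its vectors of length less than $\lambda$, then $z$ lies within $O(1/\lambda)$ of the dual lattice.

\begin{lemma}\label{face}
Let $h\in\mathbf H$ have rational direction, and suppose that no fiber class is orthogonal to $h$. Then $|\kappa^\perp|\ge\sqrt n/2$ for all $\kappa\in\KK_h$.
\end{lemma}
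\begin{proof}
Let $\kappa_1,\kappa_2$ be extreme points of $\KK_h$, lift them to $c_1,c_2$ by Lemma \ref{vertex}, and put $v=(\kappa_1-\kappa_2)/2$. The lattice $L=H_2(X)\cap h^\perp$ has one positive direction. So its vectors of norm less than $1$, if there are any besides zero, are multiples of one primitive class $F$ of square zero. We have $F\cdot\xi\ne0$, since the complement of $\xi$ and $h$ is definite. By hypothesis $|F\cdot\xi|\ge2$, and hence $|F^\perp|=|F\cdot\xi|/\sqrt n\ge2/\sqrt n$.

Moving $-v/2$ by at most $\sqrt n/4$ along $F^\perp$, we reach a point $z$ with $z\cdot F\in\Z$. If there is no $F$, take $z=-v/2$. By unimodularity, the dual of $L$ is the projection of $H_2(X)$ to $h^\perp$. Transference therefore gives $y\in H_2(X)$ with
$$y\cdot\xi=O(\sqrt n),\qquad |y^\perp+v/2|\le\sqrt n/4+O(1).$$
Complete it to $\delta=(y;\pm1_J;0)\in\Lambda$, where $|J|=|y\cdot\xi|$. Then $|\delta^V|^2\le2|J|=O(\sqrt n)$. In Theorem \ref{extremal} the components in $V$ thus contribute $O(k+\sqrt n)$, and we obtain
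$$\tfrac14|v|^2-|y^\perp+v/2|^2=v\cdot y-|y^\perp|^2\le O(k+\sqrt n).$$
Hence $|\kappa_1-\kappa_2|^2\le n+O(k+\sqrt n)$.

On the other hand, $|\kappa_i^\perp|^2=t(h)^2-\kappa_i^2\ge n-O(k)$. So the Euclidean inner product of $\kappa_1^\perp$ and $\kappa_2^\perp$ is at least $n/4$. This holds for all pairs of extreme points, equal or not, and the lemma follows by convexity.
\end{proof}

\begin{lemma}\label{lower}
For $h\in\mathbf H$, either $t(h)\ge-\sqrt n/100$, or there is a fiber class with $\|F\|_h=O(1/\sqrt n)$.
\end{lemma}
\begin{proof}
Let $K$ be a large constant depending only on $b$, and call $G\in H_2(X)$ short if $\|G\|_h<K/\sqrt n$. Short classes span a totally isotropic sublattice and have $|G\cdot\xi|<K$. Let $a\ge0$ be the greatest common divisor of these numbers. If $a=1$, a combination of boundedly many short classes with bounded coefficients is a fiber class.

Otherwise choose $\lambda\in[2/3,1]$ with $\lambda a\in2\Z$. For a characteristic $w$, the class $(\lambda\xi-w)/2$ is integral on short classes, because $w\cdot G\equiv G^2=0$ mod $2$. By transference and the choice of $K$, there is a characteristic $x$ with $\|x-\lambda\xi\|_h\le\sqrt n/100$. It satisfies
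$$x^2\ge0.4\,n,\qquad 0.6\,n\le x\cdot\xi\le1.01\,n,\qquad |x\cdot h|\le\sqrt n/100 .$$
Complete $x$ to a characteristic $c\in\Lambda$ with all $\eta_j=1$ and all $\veps_i\in\{\pm1,3\}$, using at most $n/200+k/2$ threes. This is possible since $x\cdot\xi\equiv n\equiv s+k$ mod $2$. Then $d(c)\ge0$ by (\ref{dc}). By (S1) one of $\pm c$ lies in $S$, so $t(h)\ge-|x\cdot h|$.
\end{proof}

\begin{theorem}\label{main}
For every $h\in\mathbf H$ there is a fiber class $F$ with
$$n\,|F\cdot h|=O\big(\sqrt n+\max\{t(h),0\}\big).$$
\end{theorem}
\begin{proof}
Define $R>1$ by $e^R=3+5\max\{t(h),0\}/\sqrt n$. It suffices to find a fiber class with $\|F\|_{h'}=O(1/\sqrt n)$ for some $h'$ within distance $R+1$ of $h$. For then $|F\cdot h|\le\|F\|_{h'}\|h\|_{h'}=O(e^R/\sqrt n)$.

Suppose there is none. A fiber class orthogonal to $h'$ has norm $\sqrt{2/n}$, so Lemma \ref{face} applies at the rational directions in this ball. Its conclusion holds at the other interior points too, because the set of $h'$ with a given $\KK_{h'}$ is relatively open in a rational subspace. By Lemma \ref{lower}, $t\ge-\sqrt n/100$ on the ball.

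Let $h_*$ minimize $t$ on the closed ball of radius $R$ about $h$. The derivative of $t$ at $h_*$ in a tangent direction $v$ is the maximum of $\kappa\cdot v$ over $\KK_{h_*}$. If $h_*$ were an interior point, some $\kappa\in\KK_{h_*}$ would have $\kappa^\perp=0$, which is excluded. So $h=h_*\cosh R+w\sinh R$, where $w$ is the inward unit normal at $h_*$.

The derivative is non-negative in all inward directions. By separation, some $\kappa\in\KK_{h_*}$ has $\kappa\cdot w=|\kappa^\perp|\ge\sqrt n/2$. Therefore
$$t(h)\ge\kappa\cdot h\ge\sqrt n\Big(\frac{\sinh R}2-\frac{\cosh R}{100}\Big)\ge\frac{\sqrt n\,e^R}5,$$
contrary to the choice of $R$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{A} and \ref{B}]
Theorem \ref{A} follows by taking any $h$. For Theorem \ref{B}, remove the intersection points by adding $N$ tubes to $\Sigma'$ along arcs of $\Sigma$. Put $n'=[\Sigma']^2$ and $h=[\Sigma']/\sqrt{n'}$, and choose the forward cone to contain $h$. Lemma \ref{adj} and Proposition \ref{model}(b) give $t(h)\sqrt{n'}\le2(g(\Sigma')+N)$. Now multiply the estimate of Theorem \ref{main} by $\sqrt{n'}$.
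\end{proof}

\section{Classes of negative self-intersection}
Write $g_\xi$ for the minimal genus of a surface representing $\xi$.

\begin{corollary}\label{neg}
Let $\xi\in H_2(\cp^2\#2\cpbar)$ have negative square. If some class of square zero has product $1$ with $\xi$, then $g_\xi=0$. Otherwise
$$|\xi^2|/C-1<g_\xi\le\tfrac32|\xi^2| .$$
\end{corollary}
\begin{proof}
The lower bound is Theorem \ref{A} for the opposite orientation.

Write a class as $aH-b_1E_1-b_2E_2$. The reflections in $H$, $E_i$ and $H-E_1-E_2$ are induced by diffeomorphisms \cite{Wa}. We may assume $a,b_i\ge0$, and the last reflection decreases $|a|$ whenever $a<b_1+b_2<2a$. A class of negative square has $b_1+b_2>a$, so it can be reduced to one with $b_1+b_2\ge2a$. Then $a^2\le|\xi^2|$ and $b_1^2+b_2^2\le2|\xi^2|$. A connected sum of plane curves gives the upper bound.

The same reduction carries a primitive class of square zero to the class $F=H-E_1$ of a fiber, up to renaming the $E_i$. If $F\cdot\xi=1$, then $\xi=E_1+aF-b_2E_2$. This class is represented by an immersed sphere meeting a fiber once. Remove the double points by tubing to parallel fibers \cite{No}, and restore the class by adding further fibers.
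\end{proof}

\section{Geometric intersections of surfaces}
For classes in different summands, Theorem \ref{B} takes an explicit form.

\begin{corollary}\label{sum}
Let $X$ be as in Theorem \ref{A}, and let $H_2(X)=L_1\oplus L_2$ be an orthogonal splitting. Suppose $\Sigma_i$ represents $\xi_i\in L_i$ with $n_i=\xi_i^2>0$, and that the two surfaces meet transversely in $N$ pairs of points. Assume that $\xi_1$ is primitive and that
$$\Delta=\min\{-x^2:x\in L_1,\ x\cdot\xi_1=1\}$$
is positive. If $n_1\ge\max\{C(g(\Sigma_1)+1),4C^2\}$, then
$$g(\Sigma_2)+N\ge\frac{n_1\sqrt{\Delta\,n_2}}{2C}.$$
\end{corollary}
\begin{proof}
A fiber class $F=F_1+F_2$ has $F_2^2=-F_1^2\ge\Delta$. Since $L_2$ has one positive direction, $|F\cdot\xi_2|\ge\sqrt{\Delta n_2}$. In Theorem \ref{B} the term $C\sqrt{n_1n_2}$ is then at most half of the left-hand side.
\end{proof}

For an upper bound we cut and reassemble links, in the manner of Baader \cite{Baa}.

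\begin{proposition}\label{constr}
Let $\xi_1,\xi_2\in H_2(S^2\times S^2\#S^2\times S^2)$ be orthogonal classes with squares $n_1,n_2>0$. Suppose $\xi_1$ has a fiber class, and let $j$ be the least value of $|F\cdot\xi_2|$ on such classes. Then $\xi_1$ is represented by a sphere disjoint from a representative of $\xi_2$ of genus $O(jn_1+n_2+j^2)$.
\end{proposition}
\begin{proof}
All automorphisms of the form are induced by diffeomorphisms \cite{Wa}. So we may assume that $\xi_1$ is a section of the first summand, and that a minimizing $F$ is its fiber. Then $\xi_2$ is the sum of $\pm j$ times the disjoint section of square $-n_1$ and a class $(u,v)$ of the second summand, with $2uv=n_2+j^2n_1$. The case $j=0$ is clear. Otherwise we may take $u,v\ge j$, because $F$ can be changed by either generator of the second summand.

Let $H(u,v)$ be the positive Hopf link with its components replaced by $u$ and $v$ parallel copies. In the two punctured summands, $\xi_2$ is represented by disjoint disks bounded by the torus link $T(j,jn_1)$ and by $H(u,v)$. We must join these links in the neck.

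Using $u$ saddles, one can split $H(u,v)$ into $H(u,v')$ and $H(u,v-v')$, and there is a symmetric move in $u$. Cut $H(u,v)$ in this way into blocks with sides at most $j$, all but at most one of which have a side equal to $j$. Join those into a single $H(j,\cdot)$, and cut it into $w$ copies of $H(j,j)$ and a remainder. This takes $O(uv/j)$ saddles. The at most two leftover blocks are removed with $O(j^2)$ saddles, and $0\le uv-wj^2<2j^2$.

Banding together the components of $w$ Hopf links gives an unknot with framing $2w$. So another $(2w-1)j$ saddles give $T(j,2wj)$. This differs from $T(j,jn_1)$ by at most $|2w-n_1|j^2\le n_2+4j^2$ crossings, each costing one saddle.
\end{proof}

\subsection{Examples}
In $S^2\times S^2\#S^2\times S^2$ take $\xi_1=(p,q,0,0)$ and $\xi_2=(0,0,r,s)$, with $p,q\ge2$ coprime and $r,s>0$. Primitive classes in this manifold are represented by spheres \cite{Wa}. Here $\Delta$ is the least value of $2|xy|$ on the integer solutions of $xq+yp=1$. If $\Sigma_1$ is a sphere and $pq$ is large, Corollary \ref{sum} gives
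$$g(\Sigma_2)+N\ge\frac{pq\sqrt{2\Delta\,rs}}{C}.$$
This bound is multiplicative, while the bound $pq+(r-1)(s-1)$ of \cite{St} is additive.

For $p=r=2t+1$ and $q=s=2t-1$ we have $\Delta=2t(t-1)$, so the right-hand side has order $t^4$. On the other hand, $F=(t,1-t,t,t-1)$ is a fiber class with $F\cdot\xi_2=4t^2-2t-1$. Proposition \ref{constr} gives a sphere $\Sigma_1$ and a disjoint surface $\Sigma_2$ of genus $O(t^4)$. The least value of $g(\Sigma_2)+N$, over all spheres $\Sigma_1$ and surfaces $\Sigma_2$ in these classes, therefore has order exactly $t^4$.

Strle's example in $2\cp^2\#2\cpbar$, with $\xi_1=(p,0,q,0)$ and $\xi_2=(0,r,0,s)$, is also covered. If $p\ge q+2\ge3$ and $p,q$ are coprime, every solution of $xp-yq=1$ has $|x|<|y|$. So $\Delta\ge1$. For spheres with $p^2-q^2$ large we obtain $N\ge(p^2-q^2)\sqrt{r^2-s^2}/2C$.

\begin{remark}
We have not estimated $C$, and we do not know the exact order of $N$ when both surfaces are spheres. The method does not apply to a single surface when $b_2^+(X)>2$, since there is then no wall-crossing to force the set $S$ to be non-empty.
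\end{remark}

\end{document}
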